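\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Kaz}{Kaz}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\esc}{esc}
\DeclareMathOperator{\tr}{tr}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HS}{\mathrm{HS}}

\begin{document}
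\title{Expansion in finite perfect groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The spectral gap of a random walk on a finite perfect group $G$ is determined, up to a factor $e^{O(w)}$, by the gaps in the simple quotients and by the probability of leaving a proper subgroup in one step. Here $w$ is read off from a chief series, and $w\le\varepsilon^{-1}$ if $G$ is $\varepsilon$-quasirandom. The analogous estimate for Kazhdan constants holds with no dependence on the generating set. This gives the optimal form of a theorem of Sabatini. We also disprove Sabatini's conjecture on uniform expansion of quasirandom groups, together with the version of Breuillard's conjecture that allows generating sets of arbitrary size. On the positive side, uniform expansion always lifts from the simple quotients to $G$ when $w$ is bounded.
\end{abstract}

\maketitle

\section{Introduction}

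If a Cayley graph of a finite group is an expander, then so are its projections to all quotients. The converse usually fails, but it holds for some extensions of groups of Lie type. This is useful because simple groups of bounded rank are where the method of Bourgain and Gamburd \cite{BG08,BGGT15} applies. Lindenstrauss and Varj\'u \cite{LV16} proved a converse for affine groups over prime fields, and Golsefidy and Srinivas \cite{GS24,GS25} treated direct products and several kinds of extensions.

Let $D(G)$ be the least degree of a nontrivial irreducible complex representation of $G$, and call $G$ \emph{$\varepsilon$-quasirandom} if $D(G)\ge|G|^\varepsilon$. Using \cite{GS25}, Sabatini \cite[Theorem~1.1]{Sab26} showed that for such a group and a generating set $S$,
\begin{equation}\label{eqSab}
\gap(G,S)\ \gg_{\varepsilon,|S|}\ \min_N\gap(G/N,S),
\end{equation}
where $N$ runs over the maximal normal subgroups. Our first aim is to find the correct dependence on both parameters. We work with all perfect groups, and replace $\varepsilon^{-1}$ by a smaller quantity.

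\begin{definition}
Let $G$ be a finite perfect group. The \emph{weight} of a non-central chief factor $A$ is
$$ \frac{\log|A|}{\log D(G/C_G(A))}. $$
The \emph{weight} $w(G)$ is the sum of the weights of the non-central factors in a chief series of $G$.
\end{definition}

An $\varepsilon$-quasirandom group has $w(G)\le\varepsilon^{-1}$. The class of groups of bounded weight is much larger. For example, for fixed $d$ it contains $\SL_d(\mathbb Z/n\mathbb Z)$ whenever $n$ is a product of boundedly many primes $p\ge5$, of arbitrary sizes.

For a probability measure $\mu$ on $G$, let $\gap(G,\mu)$ be the spectral gap of the symmetrized random walk, and put
$$ \esc(\mu):=\min_{H<G}\mu(G\setminus H), $$
the minimum being over proper subgroups. We write $\Kaz(G,S)$ for the Kazhdan constant, defined with squared norms as in \eqref{eqDef} below.

\begin{theorem}\label{thMain}
There is an absolute constant $C$ such that the following holds for every nontrivial finite perfect group $G$, with $N$ running over its maximal normal subgroups.
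\begin{itemize}
\item[(i)] For every probability measure $\mu$ on $G$,
$$ e^{-Cw(G)}\,\gamma\ \le\ \gap(G,\mu)\ \le\ 2\gamma,\qquad\text{where}\quad \gamma=\min\bigl\{\esc(\mu),\ \min_N\gap(G/N,\mu)\bigr\}. $$
\item[(ii)] For every generating set $S$,
$$ \Kaz(G,S)\ \ge\ e^{-Cw(G)}\min_N\Kaz(G/N,S). $$
\end{itemize}
\end{theorem}

In particular, \eqref{eqSab} improves to
\begin{equation}\label{eqSharp}
\gap(G,S)\ \ge\ e^{-C/\varepsilon}\min\bigl\{|S|^{-1},\ \min_N\gap(G/N,S)\bigr\}.
\end{equation}
The term $|S|^{-1}$ is necessary, and the exponential factors are best possible up to the value of $C$ (Example~\ref{exSharp}). For direct products of simple groups the loss is only polynomial in $w(G)$ (Proposition~\ref{propProd}). We do not know if it is polynomial in $\varepsilon^{-1}$ for all sufficiently large $\varepsilon$-quasirandom groups.

Our second aim concerns uniform expansion. Define the vertex expansion by
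$$ h(G,S):=\min_{0<|B|\le|G|/2}\frac{|SB\setminus B|}{|B|},\qquad h(G):=\min_{\langle S\rangle=G}h(G,S). $$
Breuillard's conjecture \cite{Bre14}, as formulated by Becker and Breuillard \cite[Section~1]{BB26}, says that $h(T)\gg_r1$ for all finite simple groups $T$ of Lie type of rank at most $r$. Sabatini \cite{Sab26} conjectured uniform expansion for all quasirandom groups and all generating sets. For the normalized gap this fails trivially, since a generating set may lie almost entirely in a subgroup. So the natural reading is $h(G)\gg_\varepsilon1$. We show that both conjectures are false in this generality. Let $\omega(f)$ be the number of distinct prime divisors of $f$.

\begin{theorem}\label{thFalse}
For every $f\ge2$ we have $h(\SL_2(2^f))\le30\,\omega(f)^{-1/2}$.
\end{theorem}

These groups are simple, of rank one, and $\frac14$-quasirandom. The generating sets that we use have unbounded size. Breuillard's conjecture for a bounded number of generators remains open, and we do not settle it here. We do show that any failure of uniform expansion comes from the simple quotients.

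\begin{theorem}\label{thUnif}
Let $G$ be a nontrivial finite perfect group, and let $h_0$ be the minimum of $h(T)$ over its simple quotients $T$. Then, for an absolute constant $C$,
$$ e^{-Cw(G)}h_0^6\ \le\ h(G)\ \le\ h_0 . $$
Moreover $\gap(G,\mu)\ge e^{-Cw(G)}h_0^6\,\esc(\mu)$ for every probability measure $\mu$.
\end{theorem}

Uniform expansion is known at most primes, by Breuillard and Gamburd \cite{BG10} for $\SL_2(p)$ and by Becker and Breuillard \cite{BB26} in bounded rank. The latter paper also treats perfect algebraic groups. Theorem~\ref{thUnif} carries this over to abstract groups.

\begin{corollary}\label{corBB}
Fix $W,f_0\ge1$ and $0<\delta<1$. There are $c>0$ and a set of primes $\mathcal P$, with at most $X^\delta$ members below $X$ for every $X$, such that the following holds. Let $G\neq 1$ be perfect with $w(G)\le W$. Suppose that each simple quotient of $G$ is of Lie type over some field $\F_{p^f}$ with $p\notin\mathcal P$ and $f\le f_0$. Then
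$$ h(G)\ge c,\qquad \diam(G)\le c^{-1}\log|G|,\qquad \gap(G,\mu)\ge c\esc(\mu)\ \text{ for all }\mu. $$
\end{corollary}

As in \cite{Sab26}, the proof of Theorem~\ref{thMain} alternately removes the center and a minimal normal subgroup $N$, and the central step is essentially taken from there. The other steps use neither \cite{GS24,GS25} nor the Bourgain--Gamburd method. We start from a unit vector $v$ and transform it so that $\|gv-v\|$ grows by at most a controlled factor, for all $g\in G$ at once. Either we reach a representation of a proper quotient, or we reach a vector whose $N$-translates are almost orthonormal. In the second case the elements that almost fix this vector generate a complement of $N$. No generating set enters the argument, which is why the constants do not depend on one.

Section~\ref{secPre} contains the preliminaries, and Section~\ref{secStep} the inductive step. Theorem~\ref{thMain} is proved in Section~\ref{secExp}. Section~\ref{secUnif} deals with uniform expansion; the proof of Theorem~\ref{thFalse} given there is independent of the earlier sections.

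\vspace{0.1cm}\noindent
{\bfseries Notation.}
Groups are finite, representations are unitary and finite-dimensional, and logarithms are natural. The symbol $\E$ denotes a uniform average, and $\diam(G)$ is the largest diameter of a connected Cayley graph of $G$. Constants implied by $O(\cdot)$ and $\ll$ are absolute unless they carry a subscript.

\section{Preliminaries}\label{secPre}

\subsection{Displacement functions}

For a vector $v$ in a representation of $G$, put
$$ \phi_v(g):=\langle gv,v\rangle,\qquad \ell_v(g):=\|gv-v\|^2=2\bigl(\|v\|^2-\operatorname{Re}\phi_v(g)\bigr). $$
The function $\sqrt{\ell_v}$ is subadditive and invariant under inversion. We call $\ell_v$ a \emph{displacement function} of $G$ if $v$ is a unit vector in a representation without nonzero invariant vectors. With $\ell$ running over displacement functions, we have
\begin{equation}\label{eqDef}
\gap(G,\mu)=\tfrac12\min_\ell\sum_g\mu(g)\ell(g),\qquad \Kaz(G,S)=\min_\ell\max_{s\in S}\ell(s),
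\end{equation}
and $\gap(G,S)$ is the case where $\mu$ is uniform on $S$.

Let $v$ be any vector, and let $v_0$ be its component orthogonal to the invariant vectors. Then $\ell_v=\ell_{v_0}$ and $\E\ell_v=2\|v_0\|^2$. Hence, if $v_0\ne0$,
\begin{equation}\label{eqNorm}
\ell_v/\|v_0\|^2=2\ell_v/\E\ell_v\quad\text{is a displacement function.}
\end{equation}
If $v$ is a unit vector and $z=(v\otimes\overline v)^{\otimes k}$, then
\begin{equation}\label{eqTensor}
\phi_z=|\phi_v|^{2k},\qquad \ell_z\le2k(1-|\phi_v|^2)\le2k\,\ell_v .
\end{equation}

\begin{definition}
A function $\ell\colon G\to[0,\infty)$ \emph{descends to $G/N$ with loss $L$} if $\ell'\le L\ell$ pointwise on $G$ for some displacement function $\ell'$ of $G/N$. It \emph{detects a subgroup with loss $L$} if $1_{G\setminus H}\le L\ell$ for some proper subgroup $H$.
\end{definition}

\subsection{Positive definite functions}

We write $\phi\preceq\psi$ if $\psi-\phi$ is positive definite. A positive definite function has nonnegative sum. By the Schur product theorem, $0\preceq\phi\preceq\psi$ implies $|\phi|^{2k}\preceq|\psi|^{2k}$.

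Let $N\unlhd G$. We call a function $\psi$ on $N$ \emph{admissible} if it is positive definite and invariant under conjugation by $G$, with $\psi(1)\le1$ and $\sum_N\psi=0$. Then
\begin{equation}\label{eqAdm}
\psi=\sum_\theta c_\theta\,\frac{\theta}{\theta(1)},\qquad c_\theta\ge0,\qquad\sum_\theta c_\theta\le1,
\end{equation}
where $\theta$ runs over the nontrivial irreducible characters of $N$, and $c_\theta$ is constant on $G$-orbits.

Let $\mathbb C[N]$ have orthonormal basis $(\delta_n)_{n\in N}$. For $v$ in a representation $V$ of $G$, define
$$ U_v\colon\mathbb C[N]\to V,\qquad U_v\delta_n=nv. $$
Every $N$-equivariant map $\mathbb C[N]\to V$ has this form. The matrix of $U_v^*U_v$ is $(\phi_v(x^{-1}y))_{x,y\in N}$. If $\alpha_g\delta_n=\delta_{gng^{-1}}$, then
\begin{equation}\label{eqU}
U_{gv}=g\,U_v\,\alpha_g^{-1},\qquad \|U_{gv}-U_v\|_\HS^2=|N|\,\ell_v(g).
\end{equation}
We also need the inequality of Araki and Yamagami \cite{AY81} for $|X|=(X^*X)^{1/2}$:
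\begin{equation}\label{eqAY}
\bigl\||X|-|Y|\bigr\|_\HS^2\le2\,\|X-Y\|_\HS^2 .
\end{equation}

\subsection{Chief factors}

If a group $Q$ acts nontrivially on a set of size $n$, then $D(Q)<n$. So every non-central chief factor has weight greater than $1$. By the Jordan--H\"older theorem, $w(G)$ does not depend on the chief series.

The next lemma is a variant of the affine conjugating trick of Eberhard, Murphy, Pyber and Szab\'o \cite{EMPS25}, and the proof follows their idea. We write $jX$ for the $j$-fold sumset.

\begin{lemma}[Covering]\label{lemCover}
Let a perfect group $Q$ act irreducibly and nontrivially on an abelian group $M$, and write $|M|=D^m$ with $D=D(Q)$. If $X\subseteq M$ is symmetric and $Q$-invariant, and $0\in X\ne\{0\}$, then $jX=M$ for $j=6(\lfloor m\rfloor+1)9^{\lfloor4m\rfloor}$.
\end{lemma}
\begin{proof}
Since $|M|=D^m$, there is $0\le i\le\lfloor4m\rfloor$ such that $A=9^iX$ satisfies $|9A|\le D^{1/4}|A|$. We claim that $gx-x\in6A$ for all $g\in Q$ and $x\in M$. As $X$ generates $M$, it suffices to pass from $x'$ to $x=x'+a$ with $a\in X$. The claim for $x'$ gives $gx-x\in8A$, so all the sets $gx+A$ lie in $x+9A$. By Cauchy--Schwarz,
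$$ \E_{g,g'}\,|(gx+A)\cap(g'x+A)|\ge|A|^2/|9A|\ge D^{-1/4}|A| . $$
The intersection is empty unless $g^{-1}g'$ lies in $B=\{b\in Q:bx-x\in2A\}$. Hence $|B|\ge D^{-1/4}|Q|>D^{-1/3}|Q|$. The Gowers trick \cite[Corollary~1]{NP11} says that a set of this size satisfies $B^3=Q$, and the claim follows.

Let $t=\lfloor m\rfloor+1$. A nontrivial character of $M$ has an orbit of size greater than $D$, so it is fixed by $t$ random elements of $Q$ with probability less than $D^{-t}<|M|^{-1}$. Thus some $g_1,\ldots,g_t$ have no common nontrivial fixed character. This means that $M=\sum_i(g_i-1)M\subseteq6tA$.
\end{proof}

The classification of finite simple groups enters through the next two lemmas.

\begin{lemma}\label{lemSize}
Let $G$ be perfect, and let $N\cong T^s$ be a minimal normal subgroup of weight $m$, with $T$ non-abelian simple.
\begin{itemize}
\item[(i)] If $s\ge2$, then $|T|\le e^m$ and $s\le\log|N|\le m^2$.
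\item[(ii)] If $s=1$, then $G/C_G(N)\cong T$. If $T$ is of Lie type then its rank is $O(m)$, and otherwise $\log|T|\ll m^2$.
\end{itemize}
\end{lemma}
\begin{proof}
Put $D=D(G/C_G(N))$. In (i), the action on the simple factors gives $D<s$. So $m\ge s\log|T|/\log s\ge\max\{\log|T|,\log s\}$, and $\log|N|=m\log D\le m^2$.

In (ii), $G/C_G(N)$ is perfect and almost simple, hence simple because $\mathrm{Out}(T)$ is solvable. If $T$ has rank $r$ over $\F_q$, then $\log|T|\gg r^2\log q$, and $T$ has a proper subgroup of index $q^{O(r)}$. Thus $m\gg r$. If $T=\Alt(n)$, then $D<n$ and $m\gg n$. There are only finitely many other cases.
\end{proof}

\begin{lemma}[Character sums]\label{lemChar}
In the setting of Lemma~\ref{lemSize}, there is a positive integer $k\ll m^6$ such that $\sum_N|\psi|^{2k}\le1.001$ for every admissible $\psi$.
\end{lemma}
\begin{proof}
We may assume $\psi(1)=1$. Suppose first that $N=T$ is of Lie type of rank $r$ over $\F_q$. Gluck \cite{Glu93} proved that $|\theta(n)|\ll q^{-1/2}\theta(1)$ for all $n\ne1$ and all nontrivial irreducible $\theta$. If $q$ exceeds an absolute constant, \eqref{eqAdm} gives $|\psi(n)|\le q^{-1/4}$ for $n\ne1$. Since $|T|\le q^{O(r^2)}$, we can take $k\ll r^2\ll m^2$.

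In all other cases $\log|N|\ll m^2$ by Lemma~\ref{lemSize}. The function $\lambda=(1-|\psi|^2)^{1/2}$ is subadditive, and invariant under inversion and $G$-conjugation. By \eqref{eqAdm} we have $\E|\psi|^2=\sum c_\theta^2/\theta(1)^2\le1/4$, so $\max\lambda\ge1/2$.

Let $1\ne n\in N$. Some commutator $[n,t]$ is a nontrivial element of a simple factor of $N$. By Liebeck and Shalev \cite[Theorem~1.1]{LS01}, every element of $T$ is a product of $O(\log|T|)$ elements of any given nontrivial conjugacy class. Since $G$ is transitive on the factors, every element of $N$ is a product of $O(\log|N|)$ $G$-conjugates of $n^{\pm1}$. Hence $1-|\psi(n)|^2\gg(\log|N|)^{-2}$, and we can take $k\ll(\log|N|)^3\ll m^6$.
\end{proof}

\section{Minimal normal subgroups}\label{secStep}

\subsection{Finding a complement}

The following lemma holds for every finite group. The nonnegativity of $\phi_z$ is what allows us to select one element from a coset.

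\begin{lemma}[Splitting]\label{lemSplit}
Let $1\ne N\unlhd G$ and $\delta=1/200$. Let $z$ be a unit vector in a representation $V$ of $G$, with $\phi_z\ge0$ on $G$ and $\sum_N\phi_z\le1+\delta$. Then $\ell_z$ descends to $G/N$ or detects a subgroup, with loss $O(1)$.
\end{lemma}
\begin{proof}
Write $\phi=\phi_z$. The group $G$ acts by conjugation on $\End(V)$, which we equip with the Hilbert--Schmidt norm. The vector $R=|N|^{-1/2}U_zU_z^*$ is fixed by $N$, so it generates a representation of $G/N$. We have
$$ \phi_R(g)=\frac1{|N|}\sum_{n,n'\in N}|\langle gnz,n'z\rangle|^2=\sum_{n\in N}\phi(gn)^2 . $$
The matrix $U_z^*U_z$ is nonnegative with row sums at most $2$, so $U_z$ and $U_{gz}$ have operator norm at most $\sqrt2$. Since $gRg^{-1}=|N|^{-1/2}U_{gz}U_{gz}^*$, \eqref{eqU} gives $\ell_R\le8\ell_z$. If $\E\ell_R\ge2\delta$, then $\ell_z$ descends to $G/N$ with loss $8/\delta$, by \eqref{eqNorm}.

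Otherwise, by Markov's inequality, more than half of the cosets $gN$ satisfy
$$ \phi_R(g)>\phi_R(1)-2\delta\ge1-2\delta . $$
If $P$ is the projection onto the $N$-invariant vectors, then
$$ \sum_{n\in N}\phi(gn)=|N|\langle gPz,Pz\rangle\le|N|\,\|Pz\|^2=\sum_{n\in N}\phi(n)\le1+\delta . $$
So each of these cosets contains an element where $\phi\ge(1-2\delta)/(1+\delta)\ge1-3\delta$. Therefore the symmetric set $A=\{g:\ell_z(g)\le6\delta\}$ meets more than half of the cosets, and $A^2N=G$.

On $A^6$ we have $\ell_z\le216\delta$, while on $N\setminus\{1\}$ we have $\ell_z\ge2-2\delta>216\delta$. Thus $A^6\cap N=1$. Put $H=A^2$. Given $x,y\in H$, choose $x'\in H$ with $xyx'^{-1}\in N$. This element lies in $A^6$, so $xy=x'$. Hence $H$ is a subgroup, and it is proper because $H\cap N=1$. As $A\subseteq H$, we get $1_{G\setminus H}\le\ell_z/(6\delta)$.
\end{proof}

\subsection{Flattening a vector}

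To apply Lemma~\ref{lemSplit} we need control of $\phi_v$ on $N$. A small additive error would be useless after summing over $N$, so we arrange an exact inequality.

\begin{lemma}[Flattening]\label{lemFlat}
Let $N\unlhd G$ and $0<\eta<1$, and let $v$ be a unit vector in a representation $V$ with $V^N=0$. Either $\ell_v$ descends to $G/C_G(N)$ with loss $2\eta^{-2}$, or there are $u\in V$ and an admissible function $\psi$ on $N$ such that
$$ \|u-v\|\le\eta,\qquad\ell_u\le\ell_v,\qquad\phi_u|_N\preceq\psi . $$
\end{lemma}
\begin{proof}
Give $\End(\mathbb C[N])$ the norm $\|\cdot\|_2=|N|^{-1/2}\|\cdot\|_\HS$, and let $g\in G$ act by conjugation by $\alpha_g$. This is a representation of $G/C_G(N)$. The vector $a=|U_v|$ has norm $1$, and $\alpha_ga\alpha_g^{-1}=|U_{gv}|$. By \eqref{eqU} and \eqref{eqAY}, $\ell_a\le2\ell_v$. Let $b=\E_g\,\alpha_ga\alpha_g^{-1}$ be the invariant component of $a$. If $\|a-b\|_2\ge\eta$, the first alternative holds by \eqref{eqNorm}.

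Assume $\|a-b\|_2<\eta$. The operator $a$ is positive semidefinite and commutes with left translations by $N$. It kills the constants, because $V^N=0$. The operator $b$ inherits these properties, commutes with every $\alpha_g$, and has $\|b\|_2\le1$. So the matrix of $b^2$ is $(\psi(x^{-1}y))$ for an admissible $\psi$. The set
$$ K=\{u\in V:\phi_u|_N\preceq\psi\}=\{u\in V:\|U_u\xi\|\le\|b\xi\|\text{ for all }\xi\in\mathbb C[N]\} $$
is closed, convex and $G$-invariant.

In the polar decomposition $U_v=Wa$, the partial isometry $W$ is $N$-equivariant. Hence $Wb=U_{u_0}$ for some $u_0$, and $u_0\in K$. Moreover
$$ \|u_0-v\|=|N|^{-1/2}\|W(b-a)\|_\HS<\eta . $$
Let $u$ be the point of $K$ nearest to $v$, so that $\|u-v\|\le\eta$. The nearest point map is $1$-Lipschitz and commutes with $G$. This gives $\ell_u\le\ell_v$.
\end{proof}

\begin{proposition}\label{propStep}
Let $G$ be perfect, and let $N$ be a non-central minimal normal subgroup of weight $m$. Let $v$ be a unit vector in a representation $V$ with $V^N=0$. Then $\ell_v$ descends to $G/N$, descends to $G/C_G(N)$, or detects a subgroup, with loss $e^{O(m)}$. If $N$ is non-abelian, the loss is $O(m^{12})$.
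\end{proposition}
\begin{proof}
If $N$ is non-abelian, take $k$ from Lemma~\ref{lemChar}. If $N$ is abelian, take $k=2j$, with $j$ from Lemma~\ref{lemCover} for the action of $G/C_G(N)$ on the dual group $\widehat N$. Apply Lemma~\ref{lemFlat} with $\eta=10^{-4}/k$. Its first alternative has loss $O(k^2)$, so we may assume that we have $u$ and $\psi$ as in the second. Note that $1-\eta\le\|u\|\le1$. It suffices to find a vector $z$ as in Lemma~\ref{lemSplit} with $\ell_z\le4k^2\ell_v$.

If $N$ is non-abelian, let $z=\|u\|^{-2k}(u\otimes\overline u)^{\otimes k}$. By \eqref{eqTensor}, $\phi_z\ge0$ and $\ell_z\le4k\ell_v$. Also
$$ \sum_N\phi_z\le(1-\eta)^{-4k}\sum_N|\psi|^{2k}\le1.002 , $$
as required.

Now let $N$ be abelian. Decompose $V=\bigoplus V_\chi$ and $u=\sum u_\chi$ according to the characters of $N$, so that $gV_\chi=V_{g\chi}$. Write $\psi=\sum c_\chi\chi$ as in \eqref{eqAdm}, and put $c=\sum c_\chi\le1$. The relation $\phi_u|_N\preceq\psi$ says that $\|u_\chi\|^2\le c_\chi$. So $u_\chi=\sqrt{c_\chi}\,e_\chi$ with $e_\chi\in V_\chi$ and $\|e_\chi\|\le1$, and
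\begin{equation}\label{eqAb}
\sum_\chi c_\chi(1-\|e_\chi\|^2)=c-\|u\|^2,\qquad\sum_\chi c_\chi\|ge_\chi-e_{g\chi}\|^2=\ell_u(g).
\end{equation}

For $x=(\chi_1,\ldots,\chi_k)$, put $\Pi(x)=\chi_1\cdots\chi_j\overline{\chi_{j+1}}\cdots\overline{\chi_k}$. Let $\Omega$ be a $G$-orbit of nontrivial characters. By Lemma~\ref{lemCover} with $X=\Omega\Omega^{-1}$, the map $\Pi\colon\Omega^k\to\widehat N$ is onto. Define a probability measure $\nu_\Omega$ on $\Omega^k$ by choosing first a uniform element of $\widehat N$, and then a uniform preimage. This measure is $G$-invariant, so its marginals are uniform on $\Omega$. Therefore
$$ \nu=\sum_\Omega\Bigl(\sum_{\chi\in\Omega}c_\chi\Bigr)\nu_\Omega $$
is a $G$-invariant measure of mass $c$ on $\widehat N^k$. Each of its marginals is $(c_\chi)$, and each fiber of $\Pi$ has mass $c/|N|$. Set
$$ y=\sum_x\sqrt{\nu(x)}\,e_x,\qquad e_x=e_{\chi_1}\otimes\cdots\otimes e_{\chi_j}\otimes\overline{e_{\chi_{j+1}}}\otimes\cdots\otimes\overline{e_{\chi_k}} . $$
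The vectors $e_x$ lie in mutually orthogonal subspaces, which are permuted by $G$. From \eqref{eqAb} we get
$$ \|y\|^2\ge c-k(c-\|u\|^2)\ge1-k(1-\|u\|^2)\ge1-2k\eta . $$
Changing one tensor factor at a time and using Cauchy--Schwarz, we also get
$$ \ell_y(g)=\sum_x\nu(x)\|ge_x-e_{gx}\|^2\le k\sum_{i=1}^k\sum_x\nu(x)\|ge_{\chi_i}-e_{g\chi_i}\|^2=k^2\ell_u(g). $$
The group $N$ acts on $e_x$ by $\Pi(x)$, so each isotypic component of $y$ has $\|y_\chi\|^2\le1/|N|$. By Parseval's identity,
$$ \sum_N|\phi_y|^2=|N|\sum_\chi\|y_\chi\|^4\le\|y\|^2 . $$
Thus $z=\|y\|^{-2}\,y\otimes\overline y$ has $\phi_z\ge0$, $\sum_N\phi_z\le\|y\|^{-2}\le1.001$ and $\ell_z\le4k^2\ell_v$.
\end{proof}

\subsection{The remaining cases}

Proposition~\ref{propStep} does not cover central subgroups, and it says nothing when $C_G(N)=1$. The first case is handled by Serre's tensor square argument \cite[Lemma~1.7.10]{BHV08}, as in \cite[Section~5.1]{Sab26}.

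\begin{lemma}\label{lemCenter}
If $G$ is perfect, every displacement function descends to $G/Z(G)$ with loss $4$.
\end{lemma}
\begin{proof}
Write $v=\sum\sqrt{c_i}\,v_i$, where the $v_i$ are unit vectors in orthogonal nontrivial irreducible subrepresentations $V_i$. The center acts trivially on each $V_i\otimes\overline{V_i}$. The unit vector $z=\bigoplus\sqrt{c_i}\,v_i\otimes\overline{v_i}$ satisfies $\ell_z\le2\ell_v$ and $\E\phi_z=\sum c_i/\dim V_i\le1/2$. Now use \eqref{eqNorm}.
\end{proof}

For the second case a crude bound is enough.

\begin{lemma}\label{lemCrude}
Let $1\ne N\unlhd G$, and let $v$ be a unit vector in a representation $V$ with $V^N=0$. Then $\ell_v$ descends to $G/N$ or detects a subgroup, with loss $O((\diam(N)\log|G|)^2)$.
\end{lemma}
\begin{proof}
Put $\lambda=\sqrt{\ell_v}$, $r=1/(6\diam(N))$, $A=\{g:\lambda(g)\le r\}$ and $Q=G/N$. If $\langle A\rangle\ne G$, we detect a subgroup with loss $r^{-2}$. So assume that $A$ generates $G$.

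We claim that the image of $A$ has size at most $|Q|/2$. If not, then $A^2N=G$, and $N\cap A^5$ generates $N$ by Schreier's lemma. Then $\lambda<1$ on $N$, whereas $\ell_v$ has average $2$ on $N$. This proves the claim.

Let $t=\lceil\log_2|G|\rceil$ and $\rho=r/t$. Define $d(gN)=\min_{n\in N}\lambda(gn)$ and $B_i=\{x\in Q:d(x)\le i\rho\}$. Since $B_0\neq\emptyset$ and $|B_t|\le|Q|/2$, there is $0\le i<t$ with $|B_{i+1}|\le2|B_i|$. The function
$$ F=\min\{\rho,\ \max\{0,(i+1)\rho-d\}\}\in\mathbb C[Q] $$
equals $\rho$ on $B_i$, vanishes outside $B_{i+1}$, and satisfies $|F(gx)-F(x)|\le\lambda(g)$. So $\ell_F\le4|B_i|\,\ell_v$. As $F$ is supported on at most half of $Q$, its component orthogonal to the constants has squared norm at least $\|F\|^2/2\ge\rho^2|B_i|/2$. By \eqref{eqNorm}, $\ell_v$ descends to $Q$ with loss $8\rho^{-2}$.
\end{proof}

\section{Expansion in perfect groups}\label{secExp}

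\subsection{Proof of Theorem~\ref{thMain}}

Both parts follow from one pointwise statement.

\begin{theorem}\label{thPoint}
Let $G$ be a nontrivial perfect group. Every displacement function of $G$ descends to a simple quotient or detects a subgroup, with loss $e^{O(w(G))}$.
\end{theorem}
\begin{proof}
We show by induction on $|G|$ that, for a suitable absolute constant $C_0$, the loss is at most $e^{C_0w(G)}$ if $Z(G)=1$, and at most $4e^{C_0w(G)}$ in general. Losses multiply under successive descents, and a subgroup detected in a quotient lifts to $G$. There is nothing to prove if $G$ is simple. If $Z(G)\ne1$, we apply Lemma~\ref{lemCenter}: the group $G/Z(G)$ has the same weight as $G$, and it has trivial center by Gr\"un's lemma.

Let $Z(G)=1$ with $G$ not simple, and let $N$ be a minimal normal subgroup whose weight $m$ is as small as possible. Given a displacement function $\ell_v$, write $v=v_1+v_2$ with $v_1\in V^N$ and $v_2\perp V^N$. Then $\ell_v=\ell_{v_1}+\ell_{v_2}$. If $\|v_1\|^2\ge1/2$, then $\ell_v$ descends to $G/N$ with loss $2$. Otherwise, at the cost of a factor $2$, we may assume $V^N=0$.

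If $C_G(N)\ne1$, we apply Proposition~\ref{propStep}. If $C_G(N)=1$, then $N\cong T^s$ is non-abelian, and $s\ge2$ by Lemma~\ref{lemSize}(ii). Babai and Seress \cite{BS92} proved that $\diam(T^s)\le20s^3\diam(T)^2$ (see also \cite{Don22}). By Lemma~\ref{lemSize}(i) this is $e^{O(m)}$, and
$$ \log|G|\le\log|\Aut(N)|\ll(\log|N|)^2\le m^4 . $$
In this case we apply Lemma~\ref{lemCrude}.

In all cases $\ell_v$ detects a subgroup or descends to some $G/K$ with $K\ne1$, with loss $e^{C_1m}$ for an absolute constant $C_1$. Since $K$ contains a minimal normal subgroup of $G$, the choice of $N$ gives $w(G/K)\le w(G)-m$. By induction the total loss is at most $4e^{C_1m+C_0(w(G)-m)}$. As $m>1$, the choice $C_0=C_1+2$ works.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thMain}]
Let $L=e^{O(w(G))}$ be the loss in Theorem~\ref{thPoint}, and apply that theorem to a function $\ell$ attaining the minimum in \eqref{eqDef}. In (i) we obtain either $L\gap(G,\mu)\ge\gap(G/N,\mu)$ for some maximal normal $N$, or $2L\gap(G,\mu)\ge\esc(\mu)$. In (ii) we obtain either $L\Kaz(G,S)\ge\Kaz(G/N,S)$, or $L\Kaz(G,S)\ge1$, because $S$ lies in no proper subgroup. Since Kazhdan constants are at most $4$ and $w(G)>1$, the lower bounds follow.

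For the upper bound in (i), it is clear that $\gap(G,\mu)\le\gap(G/N,\mu)$. If $H<G$, then \eqref{eqNorm}, applied to the point mass at $H$ in $\mathbb C[G/H]$, gives a displacement function bounded by $4\cdot1_{G\setminus H}$. Hence $\gap(G,\mu)\le2\esc(\mu)$.
\end{proof}

\begin{example}\label{exSharp}
We check that the bounds cannot be improved.
\begin{itemize}
\item[(a)] Let $T=\PSL_2(p)$ with $p\ge5$, and let $G=T\times T$. These groups are $\varepsilon$-quasirandom for a fixed $\varepsilon$. Let $S$ consist of the diagonal subgroup and one more element. Both simple quotients have gap at least $1/2$, but $\gap(G,S)\le2/|S|$. So the term $|S|^{-1}$ is needed in \eqref{eqSharp}.

\item[(b)] The following groups are used in \cite{Sab26} as examples of large diameter. For a prime $p\ge7$, let $M$ be the sum-zero submodule of $\F_p^5$ and let $G=M\rtimes\Alt(5)$. Then $D(G)=3$ and $w(G)=\log(60p^4)/\log3$, so $G$ is $\varepsilon$-quasirandom with $\varepsilon^{-1}=w(G)$. Let $S=\Alt(5)\cup\{a\}$, where $a=(1,-1,0,0,0)$. This set generates $G$, it has $61$ elements, and the only simple quotient has gap at least $1/2$. Induce the character $x\mapsto e^{2\pi ix_1/p}$ from $M$ to $G$, and let $v$ be an $\Alt(5)$-invariant unit vector. Then $\ell_v(a)\le4\pi^2/p^2$. Hence
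$$ 2\gap(G,S)\le\Kaz(G,S)\ll3^{-w(G)/2}. $$
So the exponential loss is needed in both parts of Theorem~\ref{thMain} and in \eqref{eqSharp}.
\end{itemize}
\end{example}

\subsection{Direct products}

For direct products we can remove half of the factors at each step.

\begin{proposition}\label{propProd}
If $G=T_1\times\cdots\times T_n$ with each $T_i$ non-abelian simple, then the loss in Theorem~\ref{thPoint} is $O(w(G)^{16})$. So the same factor can replace $e^{Cw(G)}$ in Theorem~\ref{thMain}.
\end{proposition}
\begin{proof}
Assume $n\ge2$. Every displacement function is a convex combination of displacement functions of irreducible representations. Consider one of these, with $v\in\bigotimes_{i\in J}V_i$ and each $V_i$ a nontrivial irreducible representation of $T_i$. Suppose $|J|\ge3$, and let $I\subset J$ index the $\lfloor|J|/2\rfloor+1$ largest dimensions. With the obvious notation, $\dim V_I\ge2\dim V_{J\setminus I}$.

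View $v$ as an operator $X\colon\overline{V_I}\to V_{J\setminus I}$, and let $a=|X|$. This is a unit vector in the representation $\End(\overline{V_I})$ of $\prod_{i\in I}T_i$, and $\ell_a\le2\ell_v$ by \eqref{eqAY}. Its invariant component has squared norm $(\tr a)^2/\dim V_I\le\operatorname{rank}(a)/\dim V_I\le1/2$. So $\ell_v$ descends to $\prod_{i\in I}T_i$ with loss $4$, and $|I|-2\le(|J|-2)/2$.

After $\lceil\log_2n\rceil$ rounds, the original function dominates, with loss $4n^2$, a convex combination of displacement functions of the quotients $T_i\times T_j$ with $i\neq j$. One pair carries at least $n^{-2}$ of the mass, so we descend to it with loss $4n^4\le4w(G)^4$. Finally, split off the $T_i$-invariant component as in the proof of Theorem~\ref{thPoint}, and apply Proposition~\ref{propStep} with $N=T_i$.
\end{proof}

A polynomial loss is unavoidable here. If $G=T^n$ and $S$ is the union of the factors, then averaging one displacement function from each factor shows that $\Kaz(G,S)\le4/n$, while $\Kaz(T,T)\ge2$.

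\section{Uniform expansion}\label{secUnif}

\subsection{Irredundant generating sets}

A generating set is \emph{irredundant} if no proper subset generates. The next lemma imitates the fact that Hamming balls in the cube have small vertex boundary.

\begin{lemma}\label{lemIrr}
If $S=\{s_1,\ldots,s_k\}$ is an irredundant generating set of a group $G\ne1$, then $h(G,S)\le30k^{-1/2}$.
\end{lemma}
\begin{proof}
Let $M_i=\langle S\setminus\{s_i\}\rangle$, a proper subgroup. For each $i$ and each coset $M_ix$, choose $\xi_i(M_ix)\in\{0,1\}$ uniformly and independently, and put
$$ F(x)=\sum_{i=1}^k\xi_i(M_ix). $$
Since $s_j\in M_i$ for $i\ne j$, we have $|F(sx)-F(x)|\le1$ for all $s\in S$ and $x\in G$.

Fix $x,y\in G$, and let $n(x,y)$ be the number of $i$ with $M_ix\ne M_iy$. Then $Y=F(x)-F(y)$ is a sum of $n(x,y)$ independent symmetric variables in $\{0,\pm1\}$, each of variance $1/2$. Thus $\E Y^4\le3(\E Y^2)^2$, and H\"older's inequality gives
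$$ \E|Y|\ge\sqrt{n(x,y)/6}\ge n(x,y)/\sqrt{6k}. $$
The average of $n(x,y)$ over $x,y\in G$ is at least $k/2$. So we can fix the $\xi_i$ in such a way that
\begin{equation}\label{eqSpread}
\E_{x,y}|F(x)-F(y)|\ge\sqrt{k/24}.
\end{equation}

Let $h=h(G,S)$, and note that $0<h\le2$. Let $t$ be an integer median of $F$, and put $B_j=\{x:F(x)\ge t+j\}$ for $j\ge1$. These sets have size at most $|G|/2$, and $B_{j+1}\cup SB_{j+1}\subseteq B_j$. Hence $|B_j|\ge(1+h)|B_{j+1}|$, and $\sum_j|B_j|\le(1+h^{-1})|G|/2$. The same holds for the lower tail, so $\E|F-t|\le1+h^{-1}\le3h^{-1}$. Comparing with \eqref{eqSpread} gives $h\le6\sqrt{24/k}<30k^{-1/2}$.
\end{proof}

Subfields provide large irredundant generating sets, as is known from the work of Whiston and Saxl \cite{WS02}.

\begin{proof}[Proof of Theorem~\ref{thFalse}]
Write $f=f_1\cdots f_k$, where $k=\omega(f)$ and the $f_i$ are powers of distinct primes. Let $G=\SL_2(2^f)$ and $A_i=\SL_2(2^{f_i})\le G$.

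We first check that $H=\langle A_1,\ldots,A_k\rangle$ equals $G$. The set of $x$ with $\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)\in H$ is an additive group containing $1$. Conjugation by the diagonal matrices of $A_i$ shows that it is closed under multiplication by the squares in $\F_{2^{f_i}}$, that is, by all of $\F_{2^{f_i}}$. These subfields generate $\F_{2^f}$ as a ring. So $H$ contains all upper unitriangular matrices, and likewise all lower ones. Hence $H=G$.

Choose an irredundant generating set $S\subseteq A_1\cup\cdots\cup A_k$. For each $i$, the groups $A_j$ with $j\ne i$ lie in the proper subgroup $\SL_2(2^{f/f_i})$. So $S$ has an element that lies in $A_i$ and in no other $A_j$. Thus $|S|\ge k$, and Lemma~\ref{lemIrr} applies.
\end{proof}

By \eqref{eqCheeger} below, the Kazhdan constants and the spectral gaps of these generating sets also tend to zero as $\omega(f)\to\infty$. For the failure of uniform Kazhdan constants in infinite linear groups, see Lubotzky and Yao \cite{LY26}.

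\subsection{Proof of Theorem~\ref{thUnif} and Corollary~\ref{corBB}}

For a generating set $S$ we have
\begin{equation}\label{eqCheeger}
\frac{h(G,S)^2}{4|S|^2}\ \le\ 2\gap(G,S)\ \le\ \Kaz(G,S)\ \le\ 4h(G,S).
\end{equation}
The first inequality is Cheeger's \cite[Section~4]{HLW06}, since the normalized edge expansion is at least $h(G,S)/(2|S|)$. The last follows from \eqref{eqNorm}, applied to the indicator function of a set $B$. Lemma~\ref{lemIrr} lets us remove the dependence on $|S|$ once we minimize over generating sets. Let $\Kaz(G)$ be the minimum of $\Kaz(G,S)$ over all generating sets.

\begin{lemma}\label{lemCompare}
For every group $G\ne1$ we have $h(G)^6\ll\Kaz(G)\le4h(G)$.
\end{lemma}
\begin{proof}
Every generating set $S$ contains an irredundant one $S_0$, and $|S_0|\le900\,h(G)^{-2}$ by Lemma~\ref{lemIrr}. Now use $\Kaz(G,S)\ge\Kaz(G,S_0)$ and \eqref{eqCheeger}.
\end{proof}

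\begin{proof}[Proof of Theorem~\ref{thUnif}]
Taking full preimages of $S$ and $B$ shows that $h(G)\le h_0$. By Theorem~\ref{thMain}(ii) and Lemma~\ref{lemCompare},
$$ 4h(G)\ge\Kaz(G)\ge e^{-O(w(G))}\min_N\Kaz(G/N)\ge e^{-O(w(G))}h_0^6 . $$
Finally, for any displacement function $\ell$, the set $\{g:\ell(g)<\Kaz(G)\}$ lies in a proper subgroup. Therefore $2\gap(G,\mu)\ge\Kaz(G)\esc(\mu)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corBB}]
A simple quotient of $G$ is a chief factor of weight at most $W$, so it has rank $r=O(W)$ by Lemma~\ref{lemSize}(ii). By \cite[Theorem~1.1]{BB26}, there is a set $\mathcal P$ of the stated size such that $h(T)\gg_{r,f_0,\delta}1$ for all simple groups $T$ of Lie type of rank at most $r$ over $\F_{p^f}$, with $f\le f_0$ and $p\notin\mathcal P$. Theorem~\ref{thUnif} now gives the bounds on $h(G)$ and $\gap(G,\mu)$. Balls in a connected Cayley graph grow by a factor $1+h(G)$ until they cover more than half of $G$, and this gives the diameter bound.
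\end{proof}

\begin{remark}
Harper \cite{Har23} proved that an irredundant generating set of a simple group of Lie type of rank $r$ over $\F_{p^f}$ has size at most $(r+\omega(f))^{O(1)}$. So, in bounded rank, the obstruction in Lemma~\ref{lemIrr} occurs only when $\omega(f)$ is large. Suppose that Breuillard's conjecture holds for generating sets of each fixed size. Then Theorem~\ref{thUnif} gives uniform expansion, for all generating sets, in every family of perfect groups of bounded weight whose simple quotients of Lie type have $\omega(f)$ bounded.
\end{remark}

\begin{thebibliography}{BGGT15}

\bibitem[AY81]{AY81} H.~Araki and S.~Yamagami, \emph{An inequality for Hilbert--Schmidt norm}, Comm. Math. Phys. 81 (1981), 89--96.

\bibitem[BS92]{BS92} L.~Babai and \'A.~Seress, \emph{On the diameter of permutation groups}, European J. Combin. 13 (1992), 231--243.

\bibitem[BB26]{BB26} O.~Becker and E.~Breuillard, \emph{Uniform expansion in finite groups of Lie type}, arXiv:2608.00755.

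\bibitem[BHV08]{BHV08} B.~Bekka, P.~de~la~Harpe and A.~Valette, \emph{Kazhdan's Property (T)}, Cambridge University Press, 2008.

\bibitem[BG08]{BG08} J.~Bourgain and A.~Gamburd, \emph{Uniform expansion bounds for Cayley graphs of $\SL_2(\F_p)$}, Ann. of Math. 167 (2008), 625--642.

\bibitem[Bre14]{Bre14} E.~Breuillard, \emph{Diophantine geometry and uniform growth of finite and infinite groups}, Proceedings of the ICM, Seoul, 2014.

\bibitem[BG10]{BG10} E.~Breuillard and A.~Gamburd, \emph{Strong uniform expansion in $\SL(2,p)$}, Geom. Funct. Anal. 20 (2010), 1201--1209.

\bibitem[BGGT15]{BGGT15} E.~Breuillard, B.~Green, R.~Guralnick and T.~Tao, \emph{Expansion in finite simple groups of Lie type}, J. Eur. Math. Soc. 17 (2015), 1367--1434.

\bibitem[Don22]{Don22} D.~Dona, \emph{The diameter of products of finite simple groups}, arXiv:1902.06932.

\bibitem[EMPS25]{EMPS25} S.~Eberhard, B.~Murphy, L.~Pyber and E.~Szab\'o, \emph{Growth in linear groups}, Duke Math. J. 174 (2025).

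\bibitem[Glu93]{Glu93} D.~Gluck, \emph{Character value estimates for non-semisimple elements}, J. Algebra 155 (1993), 221--237.

\bibitem[GS24]{GS24} A.~S.~Golsefidy and S.~Srinivas, \emph{Random walks on direct products of groups}, J. Eur. Math. Soc., published online 2024.

\bibitem[GS25]{GS25} A.~S.~Golsefidy and S.~Srinivas, \emph{Random walks on group extensions}, Trans. Amer. Math. Soc. 378 (2025).

\bibitem[Har23]{Har23} S.~Harper, \emph{The maximal size of a minimal generating set}, Forum Math. Sigma 11 (2023), e70.

\bibitem[HLW06]{HLW06} S.~Hoory, N.~Linial and A.~Wigderson, \emph{Expander graphs and their applications}, Bull. Amer. Math. Soc. 43 (2006), 439--561.

\bibitem[LS01]{LS01} M.~W.~Liebeck and A.~Shalev, \emph{Diameters of finite simple groups: sharp bounds and applications}, Ann. of Math. 154 (2001), 383--406.

\bibitem[LV16]{LV16} E.~Lindenstrauss and P.~P.~Varj\'u, \emph{Spectral gap in the group of affine transformations over prime fields}, Ann. Fac. Sci. Toulouse Math. 25 (2016), 969--993.

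\bibitem[LY26]{LY26} A.~Lubotzky and J.~Yao, \emph{Non uniform Kazhdan constant for linear groups}, arXiv:2608.03561.

\bibitem[NP11]{NP11} N.~Nikolov and L.~Pyber, \emph{Product decompositions of quasirandom groups and a Jordan type theorem}, J. Eur. Math. Soc. 13 (2011), 1063--1077.

\bibitem[Sab26]{Sab26} L.~Sabatini, \emph{Cayley graphs of quasirandom groups}, arXiv:2606.03801.

\bibitem[WS02]{WS02} J.~Whiston and J.~Saxl, \emph{On the maximal size of independent generating sets of $\PSL_2(q)$}, J. Algebra 258 (2002), 651--657.

\end{thebibliography}

\end{document}
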